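\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SL}{\mathrm{SL}}
\title{Abscissae of convergence for representation\\ zeta functions of simple $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the abscissa of convergence of the representation zeta function of $\SL_n(\Z_p)$ lies between $1/4$ and $1/2+1/n$. For large $n$ the previous bounds were $1/15$ and $2$. We raise the constant $1/15$ in the gap theorem of Larsen and Lubotzky for isotropic simple $p$-adic groups to $2/9$, and we show that for groups of relative rank one its optimal value is exactly $1/4$. The lower bounds rest on counting vertices of Bruhat--Tits buildings according to their type.\footnote{2020 Mathematics Subject Classification 22E50, 11M41, 20E18.}
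\end{abstract}

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$, with ring of integers $\oo$, uniformiser $\pi$ and residue field of order $q$. Let $\mathbf G$ be an absolutely almost simple algebraic group over $F$, with Lie algebra $\g$ and Coxeter number $h$. The representation zeta function of a compact open subgroup $K$ of $\mathbf G(F)$ is
$$\zeta_K(s)=\sum_{\chi}\chi(1)^{-s},$$
where $\chi$ runs through the continuous irreducible complex characters of $K$. Its abscissa of convergence is the degree of polynomial growth of the number of characters of bounded degree. It does not change on passing to an open subgroup~\cite{LM}, so we denote it by $\alpha(\g)$. Larsen and Lubotzky, who raised the problem of computing it, found the following dichotomy.

\begin{theorem}[\cite{LL}]\label{LLthm}
One always has $\alpha(\g)\geq 2/h$. If $\g$ is anisotropic over $F$, equality holds. If $\g$ is isotropic, then $\alpha(\g)\geq 1/15$.
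\end{theorem}

Thus the abscissa tends to zero along anisotropic groups of growing dimension, but not along isotropic ones. Exact values for isotropic groups have been available only in small dimension. For $\fsl_2$, $\fsl_3$ and $\fsl_4$ they are $1$, $2/3$ and $1/2$, by work of Jaikin-Zapirain~\cite{Ja}, of Avni, Klopsch, Onn and Voll~\cite{AKOV}, and of Zordan~\cite{Zo}. Each of these equals $2/h$.

The first upper bound independent of $n$, namely $\alpha(\fsl_n)\leq22$, is due to Aizenbud and Avni~\cite{AA}. They showed that convergence of $\zeta_K(2g-2)$ is governed by the singularities of the representation variety of a surface group of genus $g$. This led to the bound $2$, for $\fsl_n$ by Budur~\cite{Bu} and Budur and Zordan~\cite{BZ}, and for all types by Herbig, Schwarz and Seaton~\cite{HSS}. That approach tests convergence at even integers and so stops at $2$. To our knowledge $1/15$ and $2$ have remained the best bounds for large $n$.

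Our lower bounds involve a count of vertices like the one which Voll used for normal zeta functions of nilpotent groups~\cite{V05}. There a local zeta function is treated as a generating function on the vertices of a Bruhat--Tits building. The weight of a vertex comes from the elementary divisors of an alternating matrix of linear forms. The vertices are counted by type, with the help of flags, and the main term is a rational function of Igusa. It is known from~\cite{Ja,V10,AKOV} that character degrees are also controlled by such an alternating matrix, of size $\dim\g$. We compare its elementary divisors with the types of vertices in the building of $\mathbf G$ itself.

\section{Statement of results}

\begin{theorem}\label{A}
Let $n\geq2$. If $\g$ is any $F$-form of $\fsl_n$, then
$$\alpha(\g)\leq\frac12+\frac1n .$$
For the split form one has
$$\alpha(\fsl_n(F))\geq\frac{\lfloor n^2/4\rfloor}{n^2-1}\geq\frac14 .$$
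\end{theorem}

Combining this with Theorem~\ref{LLthm} gives

\begin{corollary}
The largest abscissa of a group of type $A$ is $1$, and it is attained exactly in type $A_1$. The formula $\alpha(\fsl_n(F))=2/n$ fails for every $n\geq8$.
\end{corollary}

Our next two results concern the constant in Theorem~\ref{LLthm}.

\begin{theorem}\label{B}
If $\g$ is isotropic, then $\alpha(\g)\geq2/9$. If $\g$ has $F$-rank one, then $\alpha(\g)\geq1/4$.
\end{theorem}

\begin{theorem}\label{C}
There is an absolute constant $C$ such that, for every central division algebra $D$ over $F$ of odd prime degree $d$,
$$\frac{d^2}{4d^2-1}\leq\alpha(\fsl_2(D))\leq\frac14+\frac Cd .$$
\end{theorem}

\begin{corollary}
For every $F$, the infimum of $\alpha(\g)$ over all $\g$ of $F$-rank one equals $1/4$. The infimum over all isotropic $\g$ lies between $2/9$ and $1/4$.
\end{corollary}

Theorem~\ref{C} seems to be the first determination of the limiting abscissa for a family of isotropic groups of unbounded dimension. In higher rank we fall short of exact values. Theorem~\ref{A} leaves a factor of two, and we do not determine the infimum over all isotropic $\g$. We expect that $\alpha(\fsl_n(F))$ is the larger of $2/n$ and $\lfloor n^2/4\rfloor/(n^2-1)$, but we cannot prove this.

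All our lower bounds come from one sum over a building. Let $G$ be the group of $F$-points of the adjoint group of $\g$. Let $K_0$ be a compact open subgroup of $G$ which stabilises an $\oo$-lattice $L$ in $\g$.

\begin{proposition}\label{P}
If $s>0$ and $\zeta_K(s)$ converges, then so does
\begin{equation}\label{vertexsum}
\sum_{g\in G/K_0}\ \sum_{j\geq0}q^{2j\dim\g}\,|L:L\cap\pi^jgL|^{-2-s}.
\end{equation}
\end{proposition}

For $\fsl_n$ we shall find inside (\ref{vertexsum}) the Igusa function of~\cite{V05}, with a suitable choice of numerical data.

Some other ingredients are borrowed. The orbit method goes back to Howe~\cite{Ho}. The isotropic ideal in Lemma~\ref{cartan} is a lattice analogue of the one behind supercharacters of algebra groups~\cite{DI}. Lemma~\ref{volume} is an elementary form of Harish-Chandra's estimate for integrals over a unipotent radical, and its corner minors are familiar from Frobenius splitting~\cite{Kn}. Lemma~\ref{compare} is a standard use of resolution of singularities~\cite{Ig}.

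Section~\ref{prelim} collects facts about heights and lattices. Proposition~\ref{P} and Theorem~\ref{B} are proved in Sections~\ref{sP} and~\ref{sB}, and Theorems~\ref{A} and~\ref{C} in Sections~\ref{sA} and~\ref{sC}.

\section{Heights and lattices}\label{prelim}

We normalise $|\pi|=q^{-1}$. Constants implied by $\ll$ and $\asymp$ may depend on $\g$ and on fixed auxiliary choices.

The \emph{height} $\|T\|$ of an $a\times b$-matrix $T$ over $F$ is the largest absolute value of a minor of $T$. Minors of all sizes are allowed, including the empty minor $1$. The elementary divisor theorem gives $\|T\|=|\oo^b:\oo^b\cap T^{-1}\oo^a|$. We use three properties.
\begin{itemize}
\item[(H1)] Adding an integral matrix to $T$ leaves the height unchanged. Multiplying by an integral matrix, or passing to a submatrix, does not increase it. Changes of basis taken from a compact set alter it by a bounded factor.
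\item[(H2)] The height of a block triangular matrix is at least the product of the heights of its diagonal blocks.
\item[(H3)] If $T$ is square, then $\|T\|\geq\prod_\theta\max(1,|\theta|)$, where $\theta$ runs through the eigenvalues of $T$ with multiplicity.
\end{itemize}
For (H3), apply Gauss's lemma to the characteristic polynomial, whose coefficients are sums of minors.

Fix a basis of $\g$ and put $H(x)=\|\ad x\|$. Let $\kappa$ be the Killing form. For a lattice $L$ in $\g$ consider the alternating form
$$\omega_x:L\times L\to F/\oo,\qquad\omega_x(y,y')=\kappa(x,[y,y']).$$
Its radical has index $\asymp H(x)$ in $L$.

We recall the orbit method~\cite{Ho,Ja}. Let $L$ be a Lie lattice multiplied by a sufficiently high power of $p$, and let $K=\exp L$. Then the irreducible characters of $K$ correspond bijectively to the $K$-orbits on the Pontryagin dual of $L$. This dual is $\g/L^*$, where $L^*$ is the dual lattice for $\kappa$. The length of the orbit of $x$ is the index of the radical of $\omega_x$, and the degree of the character is the square root of this length. Hence, for real $s>0$,
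\begin{equation}\label{integral}
\zeta_K(s)<\infty\quad\Longleftrightarrow\quad\int_\g H(x)^{-1-s/2}\,dx<\infty .
\end{equation}

\begin{lemma}\label{iso}
Let $\omega:L\times L\to F/\oo$ be an alternating $\oo$-bilinear form on a lattice, with radical $L^\perp$. If $J$ is a sublattice with $J\subseteq J^\perp$, then
$$|L:J^\perp|^2\leq|L:L^\perp|\leq|L:J|^2 .$$
\end{lemma}

\begin{proof}
We may replace $J$ by $J+L^\perp$. Duality then gives $|J:L^\perp|=|L:J^\perp|$. So $|L:L^\perp|=|L:J^\perp|^2\,|J^\perp:J|$, and both inequalities follow.
\end{proof}

The vertices of the building of $\mathrm{PGL}_n(F)$ are the homothety classes of lattices in $F^n$. Each contains a unique lattice $\Lambda\subseteq\oo^n$ with $\Lambda\not\subseteq\pi\oo^n$. Let $\pi^{e_1},\dots,\pi^{e_n}$ be its elementary divisors, where $0=e_1\leq\dots\leq e_n$. The \emph{type} of $\Lambda$ consists of the set $I=\{i: e_{i+1}>e_i\}$ and the numbers $r_i=e_{i+1}-e_i$ for $i\in I$. By~\cite[Section 3]{V05} the number of vertices of this type is
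\begin{equation}\label{count}
b_I(q^{-1})\,q^{\sum_{i\in I}r_i\,i(n-i)},
\end{equation}
where the polynomial $b_I(q)$ counts the flags of type $I$ in $\mathbb F_q^n$.

Finally we need to compare local fields. On $\C$ we use the absolute value $z\bar z$. Let $\varphi\neq0$ and $f_1,\dots,f_k$ be polynomials in $N$ variables over a field $E$ of characteristic zero. For a local field $E'\supseteq E$ and $\sigma>0$ put
$$Z_{E'}(\sigma)=\int_{E'^N}|\varphi|\,\max(1,|f_1|,\dots,|f_k|)^{-\sigma}\,dx .$$

\begin{lemma}\label{compare}
{\rm(i)} If $Z_\C(\sigma)$ is finite for some embedding $E\to\C$, then every $Z_{E'}(\sigma)$ is finite.

{\rm(ii)} If $E=\Q$ and $Z_{E'}(\sigma)$ is finite for all finite extensions $E'$ of $\Q_p$, then $Z_\C(\sigma)$ is finite.
\end{lemma}

\begin{proof}
By Hironaka's theorem there is a smooth projective $E$-variety, birational to affine $N$-space, with two properties. The map $(1:f_1:\dots:f_k)$ is a morphism on it. The pull-back $\sum N_iE_i$ of the hyperplane at infinity and the divisor $\sum(\nu_i-1)E_i$ of $\varphi\,dx$ are supported on a divisor $\bigcup E_i$ with strict normal crossings.

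In local coordinates at an $E'$-point the integrand is $\asymp\prod|z_i|^{\nu_i-1+\sigma N_i}$, the product being over the $E_i$ through that point. So the conditions $\nu_i+\sigma N_i>0$ are sufficient for convergence over every $E'$. They are necessary whenever each $E_i$ has an $E'$-point lying on no other component. This holds for $E'=\C$ and, in (ii), for a large enough finite extension of $\Q_p$.
\end{proof}

\section{Proofs}

\subsection{Proof of Proposition~\ref{P}}\label{sP}

The adjoint group has a maximal torus which is anisotropic over $F$~\cite[Theorem 6.21]{PR}. Let $\mathfrak t$ be its Lie algebra and $N\leq G$ its normaliser, a compact group. Choose a non-empty compact open set of regular elements of $\mathfrak t$, and let $\Omega$ be the union of its $K_0$-conjugates. Then $\Omega$ is compact and open in $\g$. Put
$$X(g,j)=\pi^{-2j}g\Omega\qquad(g\in G/K_0,\ j\geq0).$$
Since $G$ preserves the measure on $\g$, we have $\vol X(g,j)\asymp q^{2j\dim\g}$.

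A point $x$ lies in only boundedly many of these sets. Indeed, on $X(g,j)$ the spectral radius of $\ad x$ is $\asymp q^{2j}$, which leaves boundedly many values of $j$. For fixed $j$, suppose that $g\Omega$ meets $g'\Omega$. An element which conjugates one regular element of $\mathfrak t$ to another normalises $\mathfrak t$. Hence $g^{-1}g'$ lies in $K_0NK_0$, which is a finite union of cosets of $K_0$.

Choose $c\geq0$ with $\kappa(\Omega,[L,L])\subseteq\pi^{-2c}\oo$. For $x\in X(g,j)$ the lattice $L\cap\pi^{j+c}gL$ is isotropic for $\omega_x$. By Lemma~\ref{iso},
$$H(x)\ll|L:L\cap\pi^jgL|^2\qquad(x\in X(g,j)).$$
Thus (\ref{vertexsum}) is bounded by a constant multiple of the integral in (\ref{integral}).\qed

\subsection{Proof of Theorem~\ref{B}}\label{sB}

Let $\eta$ be a cocharacter of the adjoint group defined over $F$. It defines a grading $\g=\bigoplus\g_i$, and we write $g_i=\dim\g_i$. We only use gradings with $g_i=0$ for $i>2$.

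The double coset $K_0\eta(\pi)^kK_0$ consists of $\asymp q^{k(g_1+2g_2)}$ cosets of $K_0$. For $g$ in this double coset and $e\in\{1,2\}$ we have
$$|L:L\cap\pi^{ek}gL|\asymp q^{k\sum_ig_i\max(0,e+i)}.$$
The sum in the exponent is $\dim\g+g_2$ if $e=1$ and $2\dim\g$ if $e=2$. If (\ref{vertexsum}) converges, the total contribution of these cosets with $j=ek$ stays bounded as $k\to\infty$. Comparing exponents gives
\begin{align}
\alpha(\g)&\geq\frac{g_1}{\dim\g+g_2},\label{e1}\\
\alpha(\g)&\geq\frac{g_1+2g_2}{2\dim\g}.\label{e2}
\end{align}

By Theorem~\ref{LLthm}, the bound $2/9$ needs proof only if $h\geq10$. We go through the classification of simple groups over $p$-adic fields~\cite{Ti}.

\emph{Inner type $A$.} Here $\g=\fsl_m(D)$ with $m\geq2$ and $D$ of degree $d$. The grading by two blocks of nearly equal size has $g_1=\lfloor m^2/4\rfloor d^2$ and $g_2=0$. So (\ref{e1}) gives
\begin{equation}\label{inner}
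\alpha(\fsl_m(D))\geq\frac{\lfloor m^2/4\rfloor d^2}{m^2d^2-1}>\frac29 .
\end{equation}

For the other classical types let $N$ be the dimension of the natural module over $\overline F$. A pair of opposite totally isotropic subspaces defined over $F$, of dimension $k$ over $\overline F$, gives a cocharacter with weights $1,0,-1$.

\emph{Unitary type.} The anisotropic kernel has dimension at most $2$, so we may take $k\geq N/2-1$. Here $g_1=2k(N-2k)$ and $g_2=k^2$. The bound (\ref{e2}) is $k(N-k)/(N^2-1)$, which exceeds $2/9$ for $N\geq6$.

\emph{Symplectic type.} Again we may take $k\geq N/2-1$. Here $g_1=k(N-2k)$ and $g_2=k(k+1)/2$. The bound (\ref{e2}) is $k(N-k+1)/(N(N+1))$, which is at least $1/4$ for $N\geq8$.

\emph{Orthogonal type.} Now $N\geq11$. The anisotropic kernel has dimension at most $4$ for quadratic forms, and at most $6$ over $\overline F$ for quaternionic forms. So every even $k\leq N/2-3$ is available, and so is some $k\geq N/2-3$. Here $g_1=k(N-2k)$ and $g_2=k(k-1)/2$. The bound (\ref{e1}) is at least $2/9$ if we take $k=2$ for $11\leq N\leq13$ and $k=4$ for $14\leq N\leq20$. For $N\geq21$ we take $k\geq N/2-3$, and (\ref{e2}) gives
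$$\alpha(\g)\geq\frac{k(N-k-1)}{N(N-1)}\geq\frac{(N-6)(N+4)}{4N(N-1)}>\frac29 .$$

\emph{Exceptional types.} For every $p$-adic form of $F_4$, $E_6$ and $E_7$, the node attached to the highest root is distinguished in the Tits index. The corresponding gradings have $g_2=1$ and $g_1=14$, $20$, $32$ respectively. Groups of type $E_8$ are split and have a grading with $g_1=64$ and $g_2=14$. The values of (\ref{e1}) are $14/53$, $20/79$, $32/134$ and $64/262$, all larger than $2/9$.

Finally let $\g$ have $F$-rank one. If $\g=\fsl_2(D)$, the fraction in (\ref{inner}) is $d^2/(4d^2-1)>1/4$. Exceptional forms have $F$-rank at least two. In the remaining cases the bounds on anisotropic kernels force $h\leq8$, and Theorem~\ref{LLthm} applies.\qed

\subsection{Proof of Theorem~\ref{A}}\label{sA}

\subsubsection{The lower bound}

Take $K_0=\mathrm{PGL}_n(\oo)$ and $L=\fsl_n(\oo)$, so that $G/K_0$ is the vertex set of the building. If the vertex $g$ has type $(I,(r_i))$ and $j=\sum r_i$, then $\pi^jgL$ is contained in $L$, with index $q^{j(n^2-1)}$. The corresponding term of (\ref{vertexsum}) is $q^{-sj(n^2-1)}$. By (\ref{count}) the sum of these terms is Igusa's function
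$$\sum_{I\subseteq\{1,\dots,n-1\}}b_I(q^{-1})\prod_{i\in I}\frac{X_i}{1-X_i},\qquad X_i=q^{i(n-i)-s(n^2-1)},$$
expanded in powers of the $X_i$. It diverges as soon as some $X_i\geq1$. Taking $i=\lfloor n/2\rfloor$ gives the lower bound.

\subsubsection{The upper bound for triangular matrices}

Here we compute $H(x)=\|\ad x\|$ on $M_n(F)$, using the lattice $L=M_n(\oo)$. This changes $H$ on $\fsl_n(F)$ by a bounded factor. Adding a scalar to $x$ does not affect $H(x)$. For $z\in M_n(F)$ let $m_k(z)$ be the largest absolute value of a minor of $z$ of size at most $k$. In particular $m_n(z)=\|z\|$.

\begin{lemma}\label{cartan}
For every $z\in M_n(F)$ we have $\prod_{k=1}^nm_k(z)\leq H(z)^{1/4}\,\|z\|^{(n+1)/2}$.
\end{lemma}

\begin{proof}
Let $\Lambda=\oo^n\cap z^{-1}\oo^n$. Its elementary divisors in $\oo^n$ are $\pi^{\mu_1},\dots,\pi^{\mu_n}$, where $\mu_1\geq\dots\geq\mu_n\geq0$ and $m_k(z)=q^{\mu_1+\dots+\mu_k}$. The form $\omega(y,y')=\Tr(z[y,y'])$ on $L$, with values in $F/\oo$, has a radical of index $H(z)$.

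Put $J=\mathrm{Hom}(\oo^n,\Lambda)$. For $y\in J$ the matrix $zy$ is integral, so $\omega(y,y')=-\Tr(zy'y)$ in $F/\oo$. Hence $y'\in L$ is orthogonal to $J$ if and only if $zy'\Lambda\subseteq\oo^n$, that is, $y'\Lambda\subseteq\Lambda$. Thus $J^\perp$ is the stabiliser of $\Lambda$ in $L$. It contains $J$, and
$$|L:J^\perp|=\prod_{i<j}q^{\mu_i-\mu_j}=\|z\|^{-(n+1)}\prod_{k=1}^nm_k(z)^2 .$$
By Lemma~\ref{iso} this is at most $H(z)^{1/2}$.
\end{proof}

\begin{lemma}\label{columns}
If $x$ is upper triangular with diagonal $\lambda_1,\dots,\lambda_n$, then
$$H(x)\geq\prod_{b=1}^n\|x-\lambda_b\|\geq\prod_{a<b}|\lambda_a-\lambda_b|^2 .$$
\end{lemma}

\begin{proof}
If $y$ has columns $y_1,\dots,y_n$, then column $b$ of $[x,y]$ is $(x-\lambda_b)y_b-\sum_{a<b}x_{ab}y_a$. So $\ad x$ is block triangular with diagonal blocks $x-\lambda_b$. Apply (H2) and then (H3).
\end{proof}

\begin{lemma}\label{volume}
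Fix $b$ and $\varepsilon>0$. For $R\geq1$, the upper triangular matrices $z$ with $z_{bb}=0$ and $\prod_km_k(z)\leq R$ form a set of measure $\ll R^{1+\varepsilon}$.
\end{lemma}

\begin{proof}
Consider the minors
$$f_0=\prod_{a\neq b}z_{aa},\qquad f_\delta=\det(z_{i,j+\delta})_{1\leq i,j\leq n-\delta}\quad(1\leq\delta<n).$$
They satisfy $|f_\delta|\leq m_{n-\delta}(z)$. So on our set $|f_0\cdots f_{n-1}|\leq R$, and all entries of $z$ have absolute value at most $R$.

Fix $0<\theta<1$. For $u\neq0$ and any $u'\in F$,
$$\int_{|t|\leq R}|ut+u'|^{-\theta}\,dt\ll R^{1-\theta}|u|^{-\theta}.$$
We integrate $|f_0\cdots f_{n-1}|^{-\theta}$ over the entries, row by row and from left to right. At each step the inequality replaces one factor by the coefficient of the current variable.

When we reach $z_{i,i+\delta}$, the factors with index less than $\delta$ involve only rows below $i$. Those with index greater than $\delta$ involve only columns to the right of $i+\delta$. So the variable occurs in a single factor, the one coming from $f_\delta$. It is the upper left entry of that determinant, which is therefore replaced by the minor with its first row and column deleted. At the end all factors equal $1$.

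Hence the integral is $\ll R^{n^2(1-\theta)}$, and our set has measure $\ll R^{\theta+n^2(1-\theta)}$. Take $\theta$ close to $1$.
\end{proof}

Let $\mathfrak b$ be the space of upper triangular matrices of trace zero, and put $\varphi(x)=\prod_{a<b}(\lambda_a-\lambda_b)$. Suppose that $x\in\mathfrak b(F)$ and $H(x)\leq R$. By Lemma~\ref{columns} we have $|\varphi(x)|\leq R^{1/2}$, and $z=x-\lambda_b$ satisfies $\|z\|\leq R^{1/n}$ for some $b$. Lemma~\ref{cartan} then gives
$$\prod_km_k(z)\leq R^{\frac14+\frac{n+1}{2n}}=R^{\frac34+\frac1{2n}}.$$
For each $b$ the map $x\mapsto x-\lambda_b$ is a linear isomorphism onto the space in Lemma~\ref{volume}. So the integral of $|\varphi|$ over $\{H\leq R\}$ is $\ll R^{5/4+1/(2n)+\varepsilon}$. Summing over $R=q^i$ we obtain
\begin{equation}\label{borel}
\int_{\mathfrak b(F)}|\varphi(x)|\,H(x)^{-\sigma}\,dx<\infty\qquad\text{for }\sigma>\frac54+\frac1{2n}.
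\end{equation}

\subsubsection{The upper bound in general}

Fix $\sigma$ as in (\ref{borel}). That estimate holds over every finite extension of $\Q_p$. By Lemma~\ref{compare}(ii), applied to the minors of $\ad x$, it also holds over $\C$.

Over $\C$ the Cauchy--Binet formula shows that $H(x)\asymp\det(1+(\ad x)^*\ad x)$, and this function is invariant under unitary conjugation. For a non-negative unitarily invariant function $\Phi$, Schur triangularisation gives the formula~\cite[Chapter 15]{Me}
$$\int_{\fsl_n(\C)}\Phi(x)\,dx=c_n\int_{\mathfrak b(\C)}\Phi(x)\,\varphi(x)\overline{\varphi(x)}\,dx .$$
Hence $H^{-\sigma}$ is integrable on $\fsl_n(\C)$.

Now let $\g$ be an $F$-form of $\fsl_n$, and embed $F$ in $\C$. Then $\g\otimes_F\C\cong\fsl_n(\C)$, and Lemma~\ref{compare}(i) shows that $H^{-\sigma}$ is integrable on $\g$. By (\ref{integral}) we get $\alpha(\g)\leq2(\sigma-1)$. Letting $\sigma$ decrease to $5/4+1/(2n)$ completes the proof.\qed

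\subsection{Proof of Theorem~\ref{C}}\label{sC}

The lower bound is (\ref{inner}). For the upper bound put $A=M_2(D)$, $\g=\fsl_2(D)$ and $Q=q^{d^2}$. We compute $\ad x$ on $A$. The absolute value of $F$ extends to $D$, and $|c|'$ denotes the distance from $c\in D$ to the centre.

Since $d$ is prime, a non-central element of $D$ generates a maximal subfield. So $\ad c$ has constant rank $d^2-d$ on the compact unit sphere of $D/F$. It follows that
\begin{equation}\label{adc}
\|\ad c\|\asymp\max(1,|c|')^{d^2-d}\qquad(c\in D).
\end{equation}

\subsubsection{Reduction to companion matrices}

For $\ell\geq0$ let $S_\ell$ be the set of matrices
$$x=\begin{pmatrix}0&\pi^{-\ell}\\ c&a\end{pmatrix},\qquad\mathrm{Trd}(a)=0,\quad|a|,|c|\leq q^\ell .$$
Every non-zero element of $\g$ has a conjugate with $x_{12}\neq0$, because its conjugates span $\g$. By compactness, finitely many conjugations reduce us to the region where $|x_{12}|\asymp|x|$, with $|x|$ the largest absolute value of an entry.

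In this region choose $\ell$ such that $q^\ell$ is about a large fixed multiple of $|x|$. Conjugation by $\left(\begin{smallmatrix}1&0\\x_{12}^{-1}x_{11}&1\end{smallmatrix}\right)$ and then by $\mathrm{diag}(1,\pi^\ell x_{12})$ takes $x$ into $S_\ell$. These matrices lie in a fixed compact set. For fixed $(x_{11},x_{12})$ the map $(x_{21},x_{22})\mapsto(c,a)$ is affine with Jacobian $\asymp1$. The pairs $(x_{11},x_{12})$ which occur have measure $\ll Q^{2\ell}$. Hence, for some constant $c_1$,
\begin{equation}\label{slice}
\vol\{x\in\g:H(x)\leq R\}\ll1+\sum_{\ell\geq0}Q^{2\ell}\vol\{x\in S_\ell:H(x)\leq c_1R\}.
\end{equation}

For $x\in S_\ell$ the first row of $[x,y]$ is
$$\bigl(\pi^{-\ell}y_{21}-y_{12}c,\ \ \pi^{-\ell}(y_{22}-y_{11})-y_{12}a\bigr).$$
No entry of $\ad x$ is larger than $q^\ell$. We may therefore eliminate $y_{21}$ and $y_{11}$ by integral row and column operations. In the remaining variables $(y_{22},y_{12})$ this gives
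\begin{equation}\label{Pi}
H(x)\asymp Q^{2\ell}\,\|\Pi\|,\qquad\Pi=\begin{pmatrix}\ad a&\ad c\\ \ad c&Z\end{pmatrix},\qquad Z(y)=\pi^\ell(ayc-cya).
\end{equation}

From now on $U\lesssim V$ means $U\ll q^{C_0d\ell}V$ for some absolute constant $C_0$. Powers of $\ell$ are absorbed by this notation.

Attach the following integers to $x\in S_\ell$. Let $r$ be the least integer $r\geq\ell/2$ with $|a|\leq q^r$ and $|c|\leq q^{2r-\ell}$, and put $w=\ell-r$. Let $v$ be the least integer $v\geq0$ with $|c|'\leq q^v$. Then $w\geq0$ and $v\leq r-w$. Let $X$ be the set of $x\in S_\ell$ with given $r$ and $v$ and with $H(x)\leq R$. We shall prove
\begin{align}
Q^{2\ell}\vol X&\lesssim R\,Q^{v},\label{bv}\\
Q^{2\ell}\vol X&\lesssim R\,Q^{w},\label{bw}\\
Q^{8\min(v,w)}&\lesssim R\qquad\text{if }X\neq\emptyset.\label{bR}
\end{align}
Together these give $Q^{2\ell}\vol X\lesssim R^{9/8}$. By (\ref{Pi}) only those $\ell$ with $q^{2d^2\ell}\ll R$ contribute to (\ref{slice}). So the left hand side of (\ref{slice}) is $\ll R^{9/8+C_1/d}$, with $C_1$ absolute. By (\ref{integral}) this yields $\alpha(\g)\leq1/4+2C_1/d$, as required.

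\subsubsection{Proof of (\ref{bv}) and (\ref{bR})}

As $a$ has trace zero, $|a|\asymp|a|'$. By (\ref{Pi}), (H1) and (\ref{adc}), the elements of $X$ satisfy $\max(1,|a|)^{d^2}\lesssim RQ^{-2\ell}$. So $a$ is confined to a set of measure $\lesssim RQ^{-2\ell}$. The entry $c$ is confined to a set of measure $\ll q^\ell Q^v$. This proves (\ref{bv}).

The entries of $Z$ are $\ll q^{3r-2\ell}=q^{r-2w}$. Multiply the second block row and column of $\Pi$ by $\pi^j$, where $j\geq0$ and $2j=\max(0,r-2w)+O(1)$, so that the lower right block becomes integral. By (H1) we may replace this block by zero. Then (H2) gives $\|\Pi\|\geq\|\pi^j\ad c\|^2$. Using (\ref{adc}) we find, if $X\neq\emptyset$, that $Q^e\lesssim R$ for
$$e=2r+2w+2v-\max(0,r-2w).$$
If $r\geq2w$, then $e=r+4w+2v\geq6w+2v$. If $r<2w$, then $r\geq v+w$ gives $e\geq4w+4v$. In both cases $e\geq8\min(v,w)$, which proves (\ref{bR}).

\subsubsection{Proof of (\ref{bw})}

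If $r=\lceil\ell/2\rceil$, then $v\leq1$ and (\ref{bw}) follows from (\ref{bv}). So assume $r>\lceil\ell/2\rceil$. A diagonal conjugation, which moves the base vertex a distance proportional to $w$ along the tree, takes $x$ to $\pi^{-r}z$, where
$$z=\begin{pmatrix}0&1\\c_0&a_0\end{pmatrix},\qquad a_0=\pi^ra,\quad c_0=\pi^{2r-\ell}c .$$
By the minimality of $r$, the pair $(a_0,c_0)$ lies in a fixed compact set $\Sigma$ not containing $(0,0)$. A nilpotent element of $A$ has square zero, so none of these $z$ is nilpotent. As their trace is zero, their semisimple parts are not central.

By (H3) we have $H(x)\gg\Delta(z)$, where $\Delta(z)=\prod_\theta\max(1,q^r|\theta|)$ and $\theta$ runs through the eigenvalues of $\ad z$ on $A$. We claim that
\begin{equation}\label{descent}
\vol\{(a_0,c_0)\in\Sigma:\Delta(z)\leq R\}\lesssim R\,Q^{-4r}.
\end{equation}
Undoing the scaling multiplies volumes by at most $Q^{3r-\ell}$. So (\ref{descent}) gives $Q^{2\ell}\vol X\lesssim RQ^{\ell-r}$, which is (\ref{bw}).

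It is enough to prove (\ref{descent}) near each point $z$ of $\Sigma$. Let $\mathfrak m$ be the centraliser in $A$ of the semisimple part $z_s$. Conjugation defines a submersion onto a neighbourhood of $z$ in $A$, both from $z+\mathfrak m$ and from the companion matrices plus scalars. The function $\Delta$ is invariant under conjugation and under adding scalars. It therefore suffices to bound the measure of the small $y\in\mathfrak m$ with $\Delta(z+y)\leq R$.

The algebra $F[z_s]$ is a product of at most two fields. If there are two, each embeds in $D$, and each factor of $\mathfrak m$ is $D$ or a maximal subfield of $D$. If $F[z_s]$ is a field $E$, then $[E:F]\in\{2,d,2d\}$ and $\dim_F\mathfrak m=4d^2/[E:F]$. When $[E:F]=2$, the algebra $\mathfrak m$ has degree $d$ over $E$ and is Brauer equivalent to $D\otimes E$. It is then a division algebra, because $d$ is odd.

Thus each simple factor of $\mathfrak m$ either has $F$-dimension at most $4d$, or is a division algebra $D_i$ of degree $d$ whose centre has degree at most $2$ over $F$. The component of $z$ in $D_i$ is central, since $D_i$ has no non-zero nilpotent elements. Let $y_i$ be the component of $y$ in $D_i$, and put $\epsilon_i=\max(q^{-r},|y_i|')$.

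On $A/\mathfrak m$ all eigenvalues of $\ad(z+y)$ have absolute value $\asymp1$. On $D_i$ all but at most $2d$ of them have absolute value $\asymp|y_i|'$, by the compactness argument used for (\ref{adc}). As $r\leq\ell$, we obtain
$$Q^{4r}\prod_i\epsilon_i^{\dim_FD_i}\lesssim\Delta(z+y).$$
The small $y$ with given values of the $\epsilon_i$ form a set of measure $\lesssim\prod_i\epsilon_i^{\dim_FD_i}$. There are $\ll(\ell+1)^2$ possible values of $(\epsilon_i)$. This proves (\ref{descent}), and with it Theorem~\ref{C}.\qed

\begin{thebibliography}{99}
\bibitem{AA} A. Aizenbud and N. Avni, \emph{Representation growth and rational singularities of the moduli space of local systems}, Invent. Math. 204 (2016), 245--316.
\bibitem{AKOV} N. Avni, B. Klopsch, U. Onn and C. Voll, \emph{Representation zeta functions of compact $p$-adic analytic groups and arithmetic groups}, Duke Math. J. 162 (2013), 111--197.
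\bibitem{Bu} N. Budur, \emph{Rational singularities, quiver moment maps, and representations of surface groups}, Int. Math. Res. Not. (2021).
\bibitem{BZ} N. Budur and M. Zordan, \emph{On representation zeta functions for special linear groups}, Int. Math. Res. Not. (2020).
\bibitem{DI} P. Diaconis and I. M. Isaacs, \emph{Supercharacters and superclasses for algebra groups}, Trans. Amer. Math. Soc. 360 (2008), 2359--2392.
\bibitem{HSS} H.-C. Herbig, G. W. Schwarz and C. Seaton, \emph{When does the zero fiber of the moment map have rational singularities?}, Geom. Topol. 28 (2024).
\bibitem{Ho} R. Howe, \emph{Kirillov theory for compact $p$-adic groups}, Pacific J. Math. 73 (1977), 365--381.
\bibitem{Ig} J.-I. Igusa, \emph{An introduction to the theory of local zeta functions}, Amer. Math. Soc., 2000.
\bibitem{Ja} A. Jaikin-Zapirain, \emph{Zeta function of representations of compact $p$-adic analytic groups}, J. Amer. Math. Soc. 19 (2006), 91--118.
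\bibitem{Kn} A. Knutson, \emph{Frobenius splitting, point-counting, and degeneration}, arXiv:0911.4941.
\bibitem{LL} M. Larsen and A. Lubotzky, \emph{Representation growth of linear groups}, J. Eur. Math. Soc. 10 (2008), 351--390.
\bibitem{LM} A. Lubotzky and B. Martin, \emph{Polynomial representation growth and the congruence subgroup problem}, Israel J. Math. 144 (2004), 293--316.
\bibitem{Me} M. L. Mehta, \emph{Random matrices}, third edition, Elsevier, 2004.
\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.
\bibitem{Ti} J. Tits, \emph{Classification of algebraic semisimple groups}, Proc. Sympos. Pure Math. 9, Amer. Math. Soc., 1966, 33--62.
\bibitem{V05} C. Voll, \emph{Functional equations for local normal zeta functions of nilpotent groups}, with an appendix by A. Beauville, Geom. Funct. Anal. 15 (2005), 274--295.
\bibitem{V10} C. Voll, \emph{Functional equations for zeta functions of groups and rings}, Ann. of Math. 172 (2010), 1181--1218.
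\bibitem{Zo} M. Zordan, \emph{Poincar\'e series of Lie lattices and representation zeta functions of arithmetic groups}, arXiv preprint, 2017.
\end{thebibliography}

\end{document}
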